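\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{Pro}{Proposition}[subsection]
\newtheorem{Le}[Pro]{Lemma}
\newtheorem{The}[Pro]{Theorem}
\theoremstyle{definition}
\newtheorem{De}[Pro]{Definition}
\theoremstyle{remark}
\newtheorem{Exm}[Pro]{Example}
\numberwithin{equation}{subsection}

\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\La{\Lambda}
\def\ka{{\mathscr K}}
\def\la{{\mathscr L}}
\def\ca{{\mathscr C}}
\def\da{{\mathscr D}}
\def\ea{{\mathscr E}}
\def\ma{{\mathscr M}}
\def\ta{{\mathscr T}}
\def\ua{{\mathscr U}}
\def\va{{\mathscr V}}
\def\one{{\mathbf 1}}
\def\HML{\mathop{\sf HML}\nolimits}
\def\Sh{\mathop{\sf SH}\nolimits}
\def\Hom{\mathop{\sf Hom}\nolimits}
\def\End{\mathop{\sf End}\nolimits}
\def\Map{\mathop{\sf Map}\nolimits}
\def\map{\mathop{\sf map}\nolimits}
\def\Fun{\mathop{\sf Fun}\nolimits}
\def\Ind{\mathop{\sf Ind}\nolimits}
\def\colim{\mathop{\sf colim}\nolimits}
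\def\Id{{\sf Id}}
\def\Mod{\mathbf{Mod}\textrm{-}}
\let\sm\setminus
\let\x\times
\let\ox\otimes

\begin{document}

\title{Minimal models of ring spectra and higher Mac Lane cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct minimal algebraic models for all ring spectra. The model
is the graded homotopy ring with a choice of matric Toda brackets
subject to two axioms, and every system of brackets satisfying the
axioms is realized. A ring spectrum comes from a chain algebra if and
only if the brackets can be chosen independently of the order of rows
and columns. This yields an interpretation of Mac~Lane cohomology, and
of the image of Shukla cohomology in it, in every dimension $n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $A$ be a ring spectrum, by which we always mean an
$\mathbb E_1$-ring. Suppose first that $A$ has only two nontrivial
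homotopy groups, a ring $R=\pi_0A$ and a bimodule $M=\pi_{n-2}A$, where
$n\ge3$. Such ring spectra are classified by Mac~Lane cohomology
\cite{laza,PW,schwede}. Chain algebras, that is, differential graded
rings, with the same homology are classified by Shukla cohomology.
Passing from a chain algebra to its ring spectrum gives a map
(see \cite{DS})
$$
\tau^n:\Sh^n(R;M)\to\HML^n(R;M).
$$
For $n=3$ Baues, Jibladze and Pirashvili \cite{BJP} found algebraic
models of these ring spectra, namely crossed extensions of square
groups. They also read off from the model the obstruction $\nu$ to
lying in the image of $\tau^3$.

In this paper we solve both problems for arbitrary ring spectra. We give
algebraic models, and we recognize the chain algebras among them. No
restriction is put on the homotopy groups; in particular $A$ need not be
connective.

The prototype is the theorem of Kadeishvili \cite{kade}: a chain algebra
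over a field is determined by its homology with multilinear operations
$m_3,m_4,\dots$, and any operations satisfying the Stasheff identities
occur. Over $\Z$ there is a version in which the homology is replaced by
a resolution \cite{sagave2}. For ring spectra the analogue of $m_3$ is
the universal Toda bracket, a class in the third Mac~Lane cohomology of
$\pi_*A$, see \cite{BD,sagave,BM}. Sagave \cite{sagave} also defined the
first higher operation when $\pi_*A$ is sparse. Toda brackets of every
length can be defined by means of higher homotopies \cite{BBG}, and
connective ring spectra have large combinatorial models, for example
simplicial theories \cite{schwede}. As far as we know, no list of
relations among higher brackets was known to guarantee that a ring
spectrum with these brackets exists.

The difficulty is that the operations are not multilinear, so that the
Stasheff identities do not carry over. We therefore keep only their sum.
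For an $A_\infty$-algebra and a strictly upper triangular matrix $d$ one
can form the matrix
$$
\kappa(d)=d^2+m_3(d,d,d)+m_4(d,d,d,d)+\cdots.
$$
Its zeros are the twisted complexes \cite{BK}, and its first
nonvanishing entries are matric Massey products \cite{may}. A
\emph{Toda ring} is a graded ring with a function $\kappa$ of this kind,
which is local in the matrix $d$ and satisfies two axioms, see
Definition \ref{toda}. The axioms are one-sided forms of the juggling
formula $a\langle b,c,e\rangle=\pm\langle a,b,c\rangle e$ and of the
formula for the indeterminacy of a bracket \cite{toda}. They are the two
basic facts of obstruction theory: the obstruction cochain is a cocycle,
and a change of the last choices adds a coboundary to it. It turns out
that nothing else is needed.

\subsection{Main theorems}

\begin{The}\label{mainth}
Equivalence classes of ring spectra are in 1-1 correspondence with
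isomorphism classes of Toda rings, the underlying graded ring being the
homotopy ring. Moreover the homotopy category of ring spectra is
equivalent to the category of Toda rings and homotopy classes of their
morphisms.
\end{The}

The detailed version is Theorem \ref{detail}. The rows and columns of
our matrices are ordered. A Toda ring is \emph{symmetric} if $\kappa$
does not depend on this order.

\begin{The}\label{chain}
A ring spectrum is equivalent to the ring spectrum of a chain algebra if
and only if it has a symmetric Toda ring as a model.
\end{The}

Thus the dependence on the order is the only obstruction to being a
chain algebra. For two homotopy groups the theorems take the following
form, which is made precise in Section \ref{maclane}.

\begin{The}\label{hml}
Let $n\ge3$. The group $\HML^n(R;M)$ is isomorphic to the group of chain
maps $X\to X\ox_RM$ of degree $-n$, given for all finite free complexes
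$X$ with an ordered basis and compatible with based subcomplexes and
quotients, modulo chain homotopies of the same kind. A class lies in the
image of $\tau^n$ if and only if it has a representative which does not
depend on the order of the bases.
\end{The}

The main step is the realization of a Toda ring in Section \ref{real}.
There the two axioms become the Kan condition for a semisimplicial set of
cycles. This construction is modelled on Quinn's bordism spaces
\cite{LM}; compare also the use of horn filling for flow categories in
\cite{AB}. Theorem \ref{chain} is proved in Section \ref{symm}. It relies
on the universal property of global Mackey functors due to Cnossen, Lenz
and Linskens \cite{CLL1,CLL2}, and on a computation given in the Appendix.

\section{Toda rings}

\subsection{Precomplexes}\label{pre}
Let $\La$ be a $\Z$-graded ring. A \emph{precomplex} $X$ is a finite
totally ordered set, whose elements $i$ are called \emph{cells} and have
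degrees $|i|\in\Z$, together with a matrix
$$
d=(d_{ij}),\qquad d_{ij}\in\La_{|j|-|i|-1},\qquad
d_{ij}=0\ \text{ unless }\ i<j.
$$
Isomorphic precomplexes are identified, and subsets of $X$ are regarded
as precomplexes.

Let $\prec$ be the transitive relation generated by the pairs $(i,j)$
with $d_{ij}\ne0$. Minimal and maximal cells are understood with respect
to $\prec$, first and last cells with respect to $<$. We write $i\ll j$
if $i\prec k\prec j$ for some $k$. If $i\prec j$ but not $i\ll j$, then
$j$ \emph{covers} $i$. A subset is \emph{closed} if it contains with each
cell $j$ all $i\prec j$. It is \emph{open} if its complement is closed,
and \emph{convex} if it is the intersection of a closed and an open
subset. For $i\prec j$ the convex subset
$$
[i,j]=\{k\mid i\preceq k\preceq j\}
$$
is an \emph{interval}, with \emph{corner} $d_{ij}$.

An \emph{operation} $\omega$ of degree $r$ with values in a graded group
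$\Gamma$ assigns to each precomplex $X$ a matrix with entries
$\omega(X)_{ij}\in\Gamma_{|j|-|i|+r}$. One requires that
$\omega(X)_{ij}$ is zero unless $i\prec j$, and that it then depends only
on the precomplex $[i,j]$. So an operation is an arbitrary function on
intervals, and no additivity is assumed. The same definition applies to
any class of precomplexes closed under passage to convex subsets.

\subsection{The axioms}
Let $\kappa$ be an operation of degree $-2$ with values in $\La$. A
\emph{complex} is a precomplex $X$ with $\kappa(X)=0$. A \emph{defining
system} is an interval all of whose proper subintervals are complexes.
Only the values on defining systems will matter, and we normalize
$\kappa(X)_{ij}$ to be zero whenever $[i,j]$ is not a defining system.

Let $Y$ be a complex. A \emph{row} over $Y$ is the row $u=(u_j)$ of a new
first cell $0$, of any degree. We denote the resulting precomplex by
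$uY$ and put
$$
c(u)_j=\kappa(uY)_{0j}.
$$

\begin{De}\label{toda}
The pair $(\La,\kappa)$ is a \emph{Toda ring} if the following holds for
every complex $Y$, every cell $j\in Y$ and all rows $u,x$ of the same
degree.
\begin{enumerate}
\item[(T1)] If $c(u)_k=0$ for all $k\ll j$, then
$\sum_lc(u)_l\,d_{lj}=0$.
\item[(T2)] If $c(u)_k=0$ for all $k\prec j$ and $x_k=0$ for all
$k\ll j$, then
$$
c(u+x)_j=c(u)_j+\sum_lx_l\,d_{lj}.
$$
\end{enumerate}
It is \emph{symmetric} if $\kappa(X)$ does not change when the total
order of $X$ is replaced by another total order refining $\prec$.
\end{De}

Since $\kappa$ is an operation, the axioms apply to the row of any cell
$i$ of a precomplex, provided the cells after $i$ form a complex. We have
$c(0)=0$, and so (T2) gives
\begin{equation}\label{product}
c(u)_j=\sum_lu_l\,d_{lj}\qquad\text{if $u_k=0$ for all $k\ll j$.}
\end{equation}
In particular every precomplex with two cells is a complex. Axiom (T2)
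also shows that the value of $\kappa$ on a defining system does not
depend on the corner.

For three cells $\kappa$ is the product in $\La$. For four cells in a
chain, with consecutive entries $a,b,e$ such that $ab=be=0$, it will turn
out to be an element of the Toda bracket $\langle a,b,e\rangle$. The next
two entries of the matrix record the choice of the nullhomotopies.

\subsection{Morphisms and homotopies}
A \emph{morphism} $f:(\La,\kappa)\to(\La',\kappa')$ consists of a
homomorphism $f_1:\La\to\La'$ of graded rings and an operation $f$ of
degree $-1$, defined on complexes and with values in $\La'$. We regard
$f(X)$ as a precomplex over $\La'$ with the same cells as $X$. The
conditions are as follows.
\begin{enumerate}
\item[(M1)] $f(X)$ is a complex for every complex $X$.
\item[(M2)] Let $i<j$, with $i$ minimal and $j$ maximal. Adding $x$ to
the entry $(i,j)$ of $X$ has the effect of adding $f_1(x)$ to the entry
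$(i,j)$ of $f(X)$.
\end{enumerate}
Morphisms are composed by $(gf)(X)=g(f(X))$.

A \emph{coloured} complex is a complex each of whose cells carries a
colour $0$ or $1$. Two morphisms $f,g$ with $f_1=g_1$ are
\emph{homotopic} if there is an operation $h$ on coloured complexes which
satisfies (M1) and (M2), agrees with $f$ on complexes of colour $0$, and
agrees with $g$ on complexes of colour $1$.

\begin{The}\label{detail}
There is a functor $(\La,\kappa)\mapsto|\La,\kappa|$ from Toda rings to
the homotopy category of ring spectra, together with a natural ring
isomorphism $\pi_*|\La,\kappa|\cong\La$. It has the following properties.
\begin{enumerate}
\item[(a)] For every ring spectrum $A$ there is a Toda ring
$(\pi_*A,\kappa)$ and an equivalence $|\pi_*A,\kappa|\to A$ which induces
the identity of $\pi_*A$.
\item[(b)] Every map $|\La,\kappa|\to|\La',\kappa'|$ is of the form $|f|$.
\item[(c)] One has $|f|=|g|$ if and only if $f$ and $g$ are homotopic.
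\item[(d)] A morphism $f$ is an isomorphism if and only if $f_1$ is
bijective.
\end{enumerate}
\end{The}

This implies Theorem \ref{mainth}. We prove it in Section \ref{proof}.
Proposition \ref{brackets} shows in addition that the values of $\kappa$
are the matric Toda brackets of $|\La,\kappa|$.

{\bf Remark.} The theorem characterizes the stable homotopy ring of
spheres in algebraic terms: it underlies the Toda ring which is initial
up to homotopy. We make no statement about higher homotopy groups of the
spaces of ring maps.

\begin{Exm}\label{dga}
Let $(B,\partial)$ be a chain algebra and $\La=H_*B$. Choose a cycle
$s(x)$ in each homology class $x$, and for each boundary $z$ an element
$t(z)$ with $\partial t(z)=z$. We require only that $s(0)=0$ and
$t(0)=0$. By induction on the size of a defining system $[i,j]$ put
$$
z_{ij}=\sum_kD_{ik}D_{kj},\qquad\kappa_{ij}=[z_{ij}],\qquad
D_{ij}=s(d_{ij})-(-1)^{|i|}t(z_{ij})\ \text{ if }\kappa_{ij}=0.
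$$
Here $D_{ij}=0$ unless $i\prec j$. One has
$$
(-1)^{|i|}\partial(D_{ik}D_{kj})=D_{ik}z_{kj}-z_{ik}D_{kj}.
$$
Summing over all $k$ shows that $z_{ij}$ is a cycle. In the situation of
(T1), summing over $k\ll j$ shows that the sum of the $z_{0l}D_{lj}$ over
the cells $l$ covered by $j$ is a boundary. In the situation of (T2), the
element $D_{0l}$ changes by a cycle in the class $x_l$. Hence we have a
Toda ring, and it is symmetric by construction.
\end{Exm}

\section{Recollections}

We use $\infty$-categories as in \cite{HTT,HA}, and write $\Mod A$ for
right $A$-modules. The ring $\pi_*A$ is the graded endomorphism ring of
$A$ in the homotopy category of $\Mod A$.

\subsection{Adjoining limits}\label{adjoin}
Let $\ka$ be a small category with a set of finite cones. There is an
$\infty$-category $\da$ with finite limits and a functor
$\iota:\ka\to\da$ with the following property
\cite[Proposition 5.3.6.2]{HTT}. For every $\ca$ with finite limits,
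restriction along $\iota$ identifies left exact functors $\da\to\ca$ with
functors $\ka\to\ca$ which take the given cones to limit cones. If $\da$
is pointed, then the colimit of
$\da\xrightarrow{\Omega}\da\xrightarrow{\Omega}\cdots$ is stable, and it
receives the universal left exact functor from $\da$ to a stable
$\infty$-category \cite[Section C.1.1]{SAG}.

\subsection{Reedy categories}\label{reedy}
A functor $\Phi$ from a Reedy category to an $\infty$-category with the
necessary limits and colimits can be built one object at a time, in order
of degree. Extending it to an object $X$ is equivalent to factoring the
map $L_X\Phi\to M_X\Phi$ from the latching to the matching object
\cite[A.2.9.14--A.2.9.16]{HTT}.

\subsection{Semisimplicial sets}\label{semi}
Let $F\to F'$ be a Kan fibration of semisimplicial sets, and suppose that
$F'$ and a subobject of $F$ carry compatible simplicial structures. Then
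$F$ has a simplicial structure compatible with both
\cite[Theorem 2.1 and Addendum 2.2]{steimle}; the absolute case is in
\cite{RS}. We call $F$ pointed if it contains a chosen copy of the
terminal semisimplicial set. It follows that a Kan fibration between
pointed Kan semisimplicial sets gives a fibre sequence of realizations.
Moreover homotopy groups and connecting maps have their usual description
by simplices and faces.

\subsection{Global Mackey functors}\label{global}
A \emph{global $\infty$-category} $\ea$ is a contravariant functor from
the $(2,1)$-category of finite groups, homomorphisms and conjugations to
$\infty$-categories. It extends to finite groupoids by taking products.
It is \emph{presentable} if all $\ea(G)$ are presentable, and all
restrictions $\alpha^*$ preserve colimits and have left adjoints
$\alpha_!$ satisfying base change for homotopy pullbacks of groupoids. It
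is moreover \emph{equivariantly semiadditive} if all $\ea(G)$ are
semiadditive and the following holds for injective $\alpha$: the
projection $\alpha^*\alpha_!\to\Id$ onto the summand of the trivial
double coset makes $\alpha_!$ right adjoint to $\alpha^*$. See
\cite{CLL1,CLL2}.

Let $\va$ be the $\infty$-category of product preserving functors from
spans of finite groupoids, with faithful right leg, to spaces. Let
$\one\in\va$ be the functor corepresented by the point.

\begin{The}[{\cite[Corollary E]{CLL2}}]\label{cll}
There is a presentable equivariantly semiadditive global
$\infty$-category $\ma$ with $\ma(1)=\va$, which is free on $\one$. In
particular, for every such $\ea$, evaluation at $\one$ is an equivalence
$\Fun^{\rm L}(\ma,\ea)\simeq\ea(1)$.
\end{The}

Here $\Fun^{\rm L}$ consists of the global functors which preserve
colimits and commute with all $\alpha_!$. For $r:G\to1$ the object
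$V_G=r_!r^*\one$ is the functor corepresented by $G$.

\section{Proof of the main result}\label{proofs}

In Sections \ref{conseq} and \ref{real} we fix a Toda ring
$(\La,\kappa)$.

\subsection{Consequences of the axioms}\label{conseq}

\begin{Le}\label{fill}
Let $Z$ be a precomplex with cells $p<q$ such that $d_{pq}=\pm1$ is the
only nonzero entry in the rows $p$ and $q$. Let $U$ be a closed subset
all of whose cells come before $p$. If $Z\sm U$ and $Z\sm\{p,q\}$ are
complexes, then there is exactly one way of changing the entries
$d_{ip}$, $i\in U$, which makes $Z$ a complex.
\end{Le}

\begin{proof}
Treat the cells $i\in U$ from the last to the first. At each step the
cells after $i$ form a complex, and for the row $u$ of $i$ we have
$c(u)_k=0$ for $k\ne p,q$. Axiom (T1) at $q$ gives $c(u)_p=0$. By (T2),
adding $x$ to $u_p$ does not change $c(u)_p$ and adds $\pm x$ to
$c(u)_q$.
\end{proof}

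We shall use the following case twice. Let $X$ be a complex with last
cell $j$. Add cells $m<p<q$ after $j$, of degrees $|j|,|j|,|j|+1$, with
$$
d_{jq}=-1,\qquad d_{mq}=d_{pq}=1.
$$
Choose the entries $d_{ip}$, $i\in X\sm j$, by Lemma \ref{fill}, and let
all other new entries be zero. This gives a complex $X^+$. Let $x$ be a
vector supported on minimal cells of $X\sm j$, and let $X^+_x$ be
obtained by adding $x$ to both columns $j$ and $m$. By (T2) the two
changes cancel at $q$, so $X^+_x$ is again a complex.

\begin{Le}\label{juggle}
Let $X=[i,j]$ be an interval. Suppose that $\kappa_{kl}=0$ except
possibly when $(k,l)=(i,j)$, or $k=i$ and $j$ covers $l$, or $l=j$ and
$k$ covers $i$. Then $(\kappa d)_{ij}=(d\kappa)_{ij}$.
\end{Le}

\begin{proof}
Insert a cell $m$ of degree $|j|-1$ just before $j$, with $d_{mj}=1$,
$d_{im}=0$ and $d_{km}=-\kappa_{kj}$ for the other cells $k$. The column
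of $m$ is supported on minimal cells of $X\sm i$. By (T2), applied to the
rows of these cells, $(X\sm i)\cup m$ is a complex. For the row $u$ of
$i$ we have $c(u)_l=\kappa_{il}$ for $l\ne m,j$, and
$c(u)_m=-(d\kappa)_{ij}$ by \eqref{product}. The only new cells with
$k\ll j$ cover $i$, and for them $\kappa_{ik}=0$. So (T1) applies at $j$
and gives the result.
\end{proof}

A \emph{column} over a complex $Y$ is the column $v$ of a new last cell
$j$. Let $c^*(v)$ be the last column of the resulting matrix $\kappa$.

\begin{Le}\label{dual}
The duals of the axioms hold for every cell $i\in Y$.
\begin{enumerate}
\item[(T1*)] If $c^*(v)_k=0$ for all $k\gg i$, then
$\sum_kd_{ik}\,c^*(v)_k=0$.
\item[(T2*)] If $c^*(v)_k=0$ for all $k\succ i$ and $x_k=0$ for all
$k\gg i$, then $c^*(v+x)_i=c^*(v)_i+\sum_kd_{ik}\,x_k$.
\end{enumerate}
\end{Le}

\begin{proof}
The first statement is Lemma \ref{juggle} if $i\prec j$, and is trivial
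otherwise. For the second we may assume that all cells of $Y$ are
$\succeq i$. We may also assume $x_i=0$, since the corner does not
matter. By hypothesis $X=(Y\sm i)\cup j$ is a complex, and $x$ is
supported on minimal cells of $X\sm j$. Extend the row $u$ of $i$ by zero
to $m,p,q$ and apply (T1) at $q$, first over $X^+$ and then over $X^+_x$.
With \eqref{product} for the cell $m$ this gives
$$
-c^*(v)_i+c(u)_p=0,\qquad
-c^*(v+x)_i+\sum_kd_{ik}\,x_k+c(u)_p=0.
$$
The term $c(u)_p$ is the same in both equations, because neither
$j\prec p$ nor $m\prec p$.
\end{proof}

Let $S^a$ be the complex with one cell, of degree $a$. For
$x\in\La_{a-b}$ let $C(x)$ be the complex with two cells of degrees $b$
and $a+1$ and entry $x$. We order the subsets $\sigma$ of
$[n]=\{0,\dots,n\}$ by the number $\sum_{r\in\sigma}2^r$.

\begin{Le}\label{cube}
For each $a\in\Z$ there are complexes $Q^n$, $n\ge-1$, whose cells are
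the subsets $\sigma\subset[n]$, in degree $a+\#\sigma$, with the
following properties. Every increasing injection $[m]\to[n]$ identifies
$Q^m$ with a closed subset of $Q^n$. The entry in row $[n]\sm r$ and
column $[n]$ is $(-1)^r$.
\end{Le}

\begin{proof}
Put $Q^{-1}=S^a$ and $Q^0=C(1)$. For $n\ge1$ the proper subsets of $[n]$
form a complex by induction, since each interval lies in a face. We need
a column $v$ with $c^*(v)=0$. Put $v_p=1$ for the last proper subset
$p=\{1,\dots,n\}$. The other cells come in consecutive pairs
$\sigma<\sigma'=\sigma\cup0$, where $\sigma\subsetneq p$, and
$d_{\sigma\sigma'}=1$. Treat the pairs from the last to the first. Then
(T1*) at $\sigma$ gives $c^*(v)_{\sigma'}=0$, and by (T2*) we can change
$v_{\sigma'}$ so that also $c^*(v)_\sigma=0$. For
$\sigma=[n]\sm\{0,r\}$ the last equation reads
$(-1)^{r-1}+v_{\sigma'}=0$, by \eqref{product}.
\end{proof}

\subsection{Realization}\label{real}
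Let $\ka$ be the category of complexes. A morphism $X\to Y$ is an
isomorphism from an open subset of $X$ onto a closed subset of $Y$, and
morphisms are composed as partial bijections. The empty complex is a zero
object. The number of cells makes $\ka$ a Reedy category.

A functor $\Phi$ from $\ka$ to an $\infty$-category with finite limits is
\emph{excisive} if $\Phi(\emptyset)$ is terminal and
$$
\Phi(U)\to\Phi(X)\to\Phi(X\sm U)
$$
is a fibre sequence for each closed $U\subset X$. It is \emph{exact} if
in addition $\Phi(C(1))$ is terminal, in all degrees. In this case $C(x)$
has a connecting map $\partial_x:\Omega\Phi(S^{a+1})\to\Phi(S^b)$, the map
$\partial_1$ is an equivalence, and we put
$$
x_*=\partial_x\partial_1^{-1}:\Phi(S^a)\to\Phi(S^b),\qquad x\in\La_{a-b}.
$$
We identify $\Omega\Phi(S^{a+1})$ with $\Phi(S^a)$ by $\partial_1$.

\begin{Pro}\label{realize}
There is a universal exact functor $\rho:\ka\to\ua$ to a stable
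$\infty$-category. The object $\rho S^0$ generates $\ua$. The maps
$$
\La_{a-b}\to\pi_0\Map(\rho S^a,\rho S^b),\qquad x\mapsto x_*,
$$
are bijective and compatible with sums, products and suspension.
\end{Pro}

\begin{proof}
\emph{Step 1: the space of cycles.} Fix $a$, take $Q^n$ from Lemma
\ref{cube}, and let $Y^n\subset Q^n$ consist of the nonempty subsets. For
a complex $X$ let $F_a(X)_n$ be the set of complexes $Z$ which have $X$
as an initial segment and satisfy $Z\sm X=Y^n$. Restriction to faces
makes $F_a(X)$ a semisimplicial set. A morphism $X\to X'$ acts by copying
the rows along the partial bijection and filling the other rows with
zeros. The result is a complex, since each of its intervals is an
interval of $X'$ or of $Z$. Thus $F_a$ is a functor on $\ka$, and
$F_a(\emptyset)$ is terminal.

For closed $U\subset X$ the map $F_a(X)\to F_a(X\sm U)$ has fibre
$F_a(U)$. It is a Kan fibration: the lifting problem for the $r$-th horn
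is solved by Lemma \ref{fill} with $p=[n]\sm r$, $q=[n]$ and $d_{iq}=0$
for $i\in U$. By \ref{semi} the realization of $F_a$, which we denote by
the same letter, is excisive.

\emph{Step 2: its homotopy groups.} For $y\in\La_{a+n-b}$ let
$\ell_n(y)\in F_a(S^b)_n$ have the entry $y$ in column $[n]$ and zero in
the other columns. These are all the simplices with trivial boundary. By
\eqref{product} there is an $(n+1)$-simplex with faces $\ell_n(y_r)$ if
and only if $\sum(-1)^ry_r=0$. Hence
$$
\pi_nF_a(S^b)=\La_{a+n-b},
$$
as groups for $n\ge1$ and as sets for $n=0$. Now consider $C(x)$. Lift
$\ell_{n+1}(y)$ from its upper cell by putting $w$ in the row of its lower
cell and in the column of the face $[n+1]\sm0$. By \eqref{product} this is
a complex if and only if $xy+w=0$. So $\partial_x$ is left multiplication
by $x$, up to a sign independent of $x$.

In particular $\partial_1$ is bijective on all homotopy groups. Moreover
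every vertex of $F_a(C(1))$ has entry zero at the upper cell, again by
\eqref{product}. Therefore $F_a(C(1))$ is contractible and $F_a$ is exact.
The map $x_*$ acts on all homotopy groups as left multiplication by $x$.

\emph{Step 3: evaluation of cycles.} Let $\Phi$ be an exact functor to
spaces and $g\in\Phi(S^a)$. We construct a natural transformation
$\beta:F_a\to\Phi$ which sends the vertex $x$ of $F_a(S^b)$ to $x_*g$.

Let $\ta$ be the category of triples $(X,n,Z)$ with $Z\in F_a(X)_n$. A
morphism to $(X',n',Z')$ is a pair $\gamma:X\to X'$, $\mu:[n]\to[n']$,
with $\mu$ an increasing injection and $\gamma_*Z=\mu^*Z'$. The sequences
$$
X\to Z\to Y^n,\qquad S^a\to Q^n\to Y^n
$$
in $\ka$ are functorial on $\ta$. The space $\Phi(Q^n)$ is contractible,
since the pairs $\sigma<\sigma\cup0$ filter $Q^n$ by copies of $C(1)$. So
we have natural maps of functors on $\ta$
$$
*\xrightarrow{\ g\ }\Phi(S^a)\xleftarrow{\ \simeq\ }
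\Omega\Phi(Y^n)\longrightarrow\Phi(X).
$$
The projection $\ta\to\ka$ is a cocartesian fibration, whose fibre over
$X$ is the category of simplices of $F_a(X)$. Hence the left Kan extension
of $*$ along it is $F_a$, and we obtain $\beta$ by adjunction. For a
vertex $x$ we have $Z=C(x)$ and $Q^0=C(1)$, so $\beta(x)=x_*g$.

\emph{Step 4: the Yoneda lemma.} Let $\iota:\ka\to\da$ be the universal
exact functor to an $\infty$-category with finite limits, see
\ref{adjoin}. The constant functor $\ka(\emptyset,-)$ is exact and
corepresents evaluation at $\emptyset$. Hence the terminal object
$\iota\emptyset$ is initial and $\da$ is pointed. The exact functor
$P_a=\Map(\iota S^a,\iota-)$ corepresents evaluation at $S^a$ on exact
functors to spaces.

Let $\alpha:P_a\to F_a$ correspond to the vertex $1\in F_a(S^a)$, and let
$\beta:F_a\to P_a$ be given by Step 3 for $g=\Id$. Then
$\beta\alpha(\Id)=1_*=\Id$, so $\beta\alpha$ is homotopic to the identity.
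Thus
$$
\alpha:\pi_0\Map(\iota S^a,\iota S^b)\to\pi_0F_a(S^b)=\La_{a-b}
$$
is injective. By Step 2 we have $\alpha(x_*)=x_*(1)=x$, so it is bijective
with inverse $x\mapsto x_*$. An identity between maps
$\iota S^a\to\iota S^b$ can therefore be checked on the vertex $1$. Step 2
then gives $x_*y_*=(xy)_*$ and
$\partial_1\,\Omega(x_*)\,\partial_1^{-1}=x_*$. Additivity follows because
$\alpha$ is a homomorphism on $\pi_1P_a(S^{b+1})$.

In particular $\Omega$ is bijective on these sets of maps. They are
therefore unchanged in the colimit $\ua$ of
$\da\xrightarrow{\Omega}\da\xrightarrow{\Omega}\cdots$, which is universal
by \ref{adjoin}. Finally $\rho S^a\simeq\Sigma^a\rho S^0$, and every
complex is filtered by its initial segments. By universality $\rho S^0$
generates $\ua$.
\end{proof}

We define
$$
|\La,\kappa|=\End_\ua(\rho S^0).
$$
Its homotopy ring is $\La$, and $\ua$ is the $\infty$-category of its
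finite right modules \cite[Theorem 7.1.2.1]{HA}. An exact functor $\Phi$
to a stable $\infty$-category extends to $\ua$. So it induces a map of
ring spectra
\begin{equation}\label{induced}
|\La,\kappa|\to\End(\Phi S^0),
\end{equation}
which is $x\mapsto x_*$ on homotopy groups. A morphism $f$ of Toda rings
is a functor $\ka\to\ka'$ which preserves closed subsets and takes $C(x)$
to $C(f_1x)$. Hence $\rho'f$ is exact, and \eqref{induced} defines $|f|$,
with $\pi_*|f|=f_1$.

\subsection{Obstruction theory}\label{obstr}
Here $\la$ is any class of precomplexes which is closed under passage to
convex subsets. It is a Reedy category in the same way as $\ka$. Let
$\Phi$ be an excisive functor from $\la$ to a stable $\infty$-category.

Let $X$ be a precomplex with a minimal cell $i$ and a maximal cell $j>i$,
such that $X\sm i$ and $X\sm j$ lie in $\la$. Put
$X^\circ=X\sm\{i,j\}$. The \emph{Toda bracket} of $X$ is the composite of
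the connecting maps
$$
o(X):\Phi(j)\to\Sigma\Phi(X^\circ)\to\Sigma^2\Phi(i).
$$
Let $E(X)$ be the space of completions of
$\Phi(X\sm j)\to\Phi(X^\circ)\to\Phi(X\sm i)$ to a cartesian square
$$
\begin{array}{ccc}
\Phi(X\sm j)&\to&V\\
\downarrow&&\downarrow\\
\Phi(X^\circ)&\to&\Phi(X\sm i).
\end{array}
$$
Taking vertical cofibres identifies $E(X)$ with the space of extensions of
$\Phi(X^\circ)\to\Sigma\Phi(i)$ to $\Phi(X\sm i)$. So $E(X)$ is nonempty
if and only if $o(X)=0$, and then $\pi_0E(X)$ is a torsor under
$\pi_0\Map(\Phi(j),\Sigma\Phi(i))$. Neither $o(X)$ nor $E(X)$ involves the
entry $d_{ij}$. If $X\in\la$, then $V=\Phi(X)$ gives a class
$e(X)\in\pi_0E(X)$.

Connecting maps are natural. Hence $o(X)$, the torsor $\pi_0E(X)$ and
$e(X)$ do not change if we delete from $X$ a closed or an open subset
which contains neither $i$ nor $j$. Two such deletions reduce $X$ to
$[i,j]$ if $i\prec j$, and to $\{i,j\}$ otherwise.

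\begin{Le}\label{extend}
Let $X$ have at least two cells. Suppose that all its proper convex subsets
lie in $\la$, but $X$ does not. The space of excisive extensions of $\Phi$
to $\la\cup\{X\}$ is $E(X)$ if $X$ is an interval. Otherwise it is
contractible.
\end{Le}

\begin{proof}
By \ref{reedy} an extension is a factorization $L\to V\to M$. Here
$L=\colim\Phi(U)$ over the proper closed subsets $U$, and $M$ is the limit
over the proper open subsets.

If $X=[i,j]$, then $L=\Phi(X\sm j)$ and $M=\Phi(X\sm i)$. Excision for the
closed subset $\{i\}$ says that the square above is cartesian. This
implies excision for every other nonempty proper closed subset $U$. Indeed
$\Phi(X^\circ)\to\Phi(X^\circ\sm U)$ and $\Phi(X\sm i)\to\Phi(X\sm U)$ have
the same fibre. By pasting of squares, $V\to\Phi(X\sm U)$ then has the same
fibre $\Phi(U)$ as $\Phi(X\sm j)\to\Phi(X^\circ\sm U)$.

If $X$ is not an interval, then it has two maximal or two minimal cells.
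The cases are dual, and we take the first. We claim that
$$
\colim_U\Phi(U\cap C)\to\Phi(C)
$$
is an equivalence for every convex $C\subset X$ on which $\Phi$ is defined
and excisive. By excision and induction it suffices to take a single cell
$C=\{k\}$. Then the diagram is the left Kan extension of its value at the
closed subset $\{l\mid l\preceq k\}$, which is proper. This proves the
claim.

Taking $C=X$, we see that $L\to V$ is an equivalence for every excisive
extension. Conversely let $V=L$, and let $U_0$ be a nonempty proper closed
subset. By the claim, $\Phi(U_0)\to V\to\Phi(X\sm U_0)$ is the colimit of
the fibre sequences $\Phi(U\cap U_0)\to\Phi(U)\to\Phi(U\sm U_0)$. So the
excisive extensions are the factorizations whose first map is an
equivalence, and these form a contractible space.
\end{proof}

Let $Y\in\la$ and $j\in Y$. Write $Y_{\ll j}$, $Y_{\prec j}$,
$Y_{\preceq j}$ for the corresponding closed subsets. For a row $u$ put
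$o(u)_j=o(uY_{\preceq j})$, which is defined if $uY_{\prec j}\in\la$. If
$j$ covers $l$, let $\partial_{lj}:\Phi(j)\to\Sigma\Phi(l)$ be the
connecting map of $\{l,j\}$. We omit suspensions of maps from the notation.

\begin{Le}\label{eilenberg}
In the following sums $l$ runs over the cells covered by $j$.
\begin{enumerate}
\item[(i)] If $uY_{\ll j}\in\la$, then
$\sum_lo(u)_l\,\partial_{lj}=0$.
\item[(ii)] Suppose that $uY_{\prec j}$ and $u'Y_{\prec j}$ lie in $\la$
and that $u=u'$ on $Y_{\ll j}$. Then
$$
o(u')_j-o(u)_j=\sum_l\delta_l\,\partial_{lj},\qquad
\delta_l=e(u'Y_{\preceq l})-e(uY_{\preceq l}).
$$
\end{enumerate}
\end{Le}

\begin{proof}
There is a fibre sequence
$\Phi(Y_{\ll j})\to\Phi(Y_{\prec j})\to\bigoplus_l\Phi(l)$. The connecting
map $\Phi(j)\to\Sigma\Phi(Y_{\prec j})$ lifts the map $(\partial_{lj})$.
Hence the composite
$$
\Phi(j)\to\bigoplus_l\Sigma\Phi(l)\to\Sigma^2\Phi(Y_{\ll j})
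\to\Sigma^3\Phi(0)
$$
is zero, which is (i). In (ii) the two connecting maps
$\Phi(Y_{\prec j})\to\Sigma\Phi(0)$ are given as extensions of one map on
$\Phi(Y_{\ll j})$. So they differ by a well-defined map
$\bigoplus_l\Phi(l)\to\Sigma\Phi(0)$. Restriction to $Y_{\preceq l}$ shows
that its components are the $\delta_l$. Now compose with the connecting
map of $j$.
\end{proof}

\begin{Pro}\label{brackets}
Let $(\La,\kappa)$ be a Toda ring and let $\Phi$ be an exact functor from
$\ka$ to a stable $\infty$-category. With $X,i,j$ as above one has:
\begin{enumerate}
\item[(O)] $o(X)=(\kappa(X)_{ij})_*$.
\item[(E)] If $X$ is a complex and $X'$ is obtained by adding $x$ to
$d_{ij}$, then $e(X')=e(X)+x_*$.
\end{enumerate}
\end{Pro}

\begin{proof}
For two cells both statements hold by the definition and the additivity of
$x_*$. So we may assume that $X=[i,j]$ has at least three cells.

For (O) insert a cell $m$ just before $j$, whose only nonzero entry is
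$d_{mj}=1$. This does not change $o(X)$. Now replace $d_{im}=0$ by
$-\kappa(X)_{ij}$. By (T2) the result is a complex, so its bracket is zero.
Lemma \ref{eilenberg} (ii) gives $-o(X)=-(\kappa(X)_{ij})_*$.

For (E) regard $x$ as a vector supported on $i$, and apply Lemma
\ref{eilenberg} (ii) to the rows of $i$ in $X^+$ and $X^+_x$ at the cell
$q$. Both brackets are zero. We have $\delta_j=e(X')-e(X)$,
$\delta_m=x_*$ and $\delta_p=0$. Hence $-\delta_j+x_*=0$.
\end{proof}

\subsection{Proof of Theorem \ref{detail}}\label{proof}
(a) Put $\La=\pi_*A$. We construct $\kappa$ and an excisive functor
$\Phi:\ka\to\Mod A$ together, by induction on the number of cells. Start
with $\Phi(S^a)=\Sigma^aA$. For a defining system $X=[i,j]$ put
$$
\kappa(X)_{ij}=o(X)\in\La_{|j|-|i|-2}.
$$
This determines the complexes with the next number of cells, and we extend
$\Phi$ to them by Lemma \ref{extend}. A choice is needed only for
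intervals. For two cells we have $\pi_0E(X)=\La_{|j|-|i|-1}$, and we take
the component $d_{ij}$. For more cells we choose a component arbitrarily if
the corner is zero, and translate it by $x$ if the corner is $x$.

The functor $\Phi$ is exact, with $x_*=x$. It satisfies (O) and (E) by
construction and by the reduction to intervals in \ref{obstr}. Now Lemma
\ref{eilenberg} (i) is (T1). In the situation of (T2), the precomplex
$(u+x)Y_{\prec j}$ is a complex because brackets do not involve corners.
So Lemma \ref{eilenberg} (ii) applies and gives (T2). Thus $(\La,\kappa)$
is a Toda ring, and \eqref{induced} is the required equivalence.

(b) Let $\varphi:A\to A'$ be a map between the two realizations. Consider
the exact functor $\Psi=\rho(-)\ox_AA'$. By induction on the number of
cells we construct $f$ and an equivalence $\theta:\rho'f\simeq\Psi$. On
$S^a$ both functors have the value $\Sigma^aA'$, and $\theta$ is the
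identity.

If $X$ is not an interval, then $f(X)$ is already determined. It is a
complex, since each of its intervals lies in the image of a proper interval
of $X$. By Lemma \ref{extend} the equivalence $\theta$ extends to $X$.

If $X=[i,j]$, then $W=f(X)$ is determined except for the entry $(i,j)$.
The equivalence $\theta$ identifies the space $E(W)$ for $\rho'$ with the
space $E(X)$ for $\Psi$, which is nonempty. By (O) and Proposition
\ref{realize}, $W$ is a complex for every value of the entry. By (E) there
is exactly one value with $e(W)=e(X)$. We take this value, and then
$\theta$ extends by Lemma \ref{extend}.

Thus (M1) holds. Property (E) for $\Psi$ and for $\rho'$ gives (M2), with
$f_1=\pi_*\varphi$. Since $\theta$ is the identity on $S^0$, we get
$|f|=\varphi$.

(c) Let $\ka^c$ be the category of coloured complexes. The proof of
Proposition \ref{realize} applies to $\ka^c$, if we give $Q^n$ the colour
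$0$ and let $F_a$ ignore the colours. The complexes $C(1)$ with two
colours show that the cells of colour $0$ generate. So forgetting colours
is an equivalence $\ua^c\to\ua$. The two inclusions $\ua\to\ua^c$ are
sections of it, and hence are equivalent over $\ua$. The component of this
equivalence at $S^0$ is the map $1_*$ from the cell of colour $0$ to the
cell of colour $1$, since $1_*$ lies over the identity. A homotopy $h$
induces a functor $\ua^c\to\ua'$ which takes $1_*$ to the identity.
Therefore $|f|=|g|$.

Conversely let $|f|=|g|$. Then $f_1=g_1$, and there is an equivalence
$\rho'g\simeq\rho'f$ which is the identity on $S^0$. By naturality for
$\partial_1$ it is homotopic to the identity on every $S^a$. Let $\Psi$ be
the composite of $\rho'f$ with the forgetful functor $\ka^c\to\ka$. We have
equivalences with $\Psi$ on the complexes of colour $0$ and on those of
colour $1$. The induction in (b), applied to the remaining coloured
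complexes, produces $h$.

(d) Let $X$ have first cell $i$ and last cell $j$, and let $X\sm i$ and
$X\sm j$ be complexes. Let $W$ be a precomplex with $W\sm i=f(X\sm i)$ and
$W\sm j=f(X\sm j)$. Property (O) for $\rho'f$ and for $\rho'$ gives
\begin{equation}\label{preserve}
\kappa'(W)_{ij}=f_1(\kappa(X)_{ij}).
\end{equation}
Suppose that $f_1$ is bijective. By \eqref{preserve}, (M2) and induction,
$f$ is a bijection on the complexes with a given set of cells. It preserves
the relation $\prec$, since $f(X)_{kl}=f_1(d_{kl})$ whenever $l$ covers
$k$. Hence the inverse bijection is an operation. It satisfies (M1) and
(M2). The converse is clear. \qed

\section{Application to chain algebras}\label{symm}

In this section we prove Theorem \ref{chain}. The symmetry allows finite
groups to act on complexes, and we use these actions to make the module
category linear over $\Z$.

\subsection{Equivariant complexes}
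Let $(\La,\kappa)$ be symmetric and $A=|\La,\kappa|$. We can now forget the
total orders and require only that $\prec$ has no cycles. For a finite
group $G$ let $\ka(G)$ be the category of $G$-objects in the resulting
category of complexes. Exact functors on $\ka(G)$ are defined by means of
the invariant closed subsets and the complexes $T\x C(1)$, where $T$ is a
finite $G$-set. We write $\Z T$ and $\La T$ for the permutation modules.

\begin{Le}\label{equiv}
There is a universal exact functor $\rho:\ka(G)\to\ua(G)$ to a stable
$\infty$-category. The objects $[T]=\rho(T\x S^0)$ generate $\ua(G)$, and
$$
\pi_*\map([T],[T'])\cong\Hom_G(\Z T,\La T').
$$
Composition is multiplication of matrices, and restriction along a
homomorphism does not change the matrices.
\end{Le}

\begin{proof}
We repeat the proof of Proposition \ref{realize}. Replace $S^a$ and $Q^n$
by $T\x S^a$ and $T\x Q^n$, elements of $\La$ by invariant matrices, and
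$F_a(X)$ by the semisimplicial set of $G$-maps $T\to F_a(X)$. An
$n$-simplex of the latter is a $G$-complex $X\cup(T\x Y^n)$.

In Step 1 the filler with $d_{iq}=0$ is unique by Lemma \ref{fill}. Since
$\kappa$ is symmetric, it commutes with the action of $G$. So we again get
Kan fibrations. Step 2 uses only \eqref{product}, and now gives the groups
of invariant matrices. Steps 3 and 4 are unchanged. Finally $\prec$ has no
cycles and $G$ is finite, so every $G$-complex has a filtration by
invariant closed subsets with quotients of the form $T\x S^b$.
\end{proof}

The universal construction is functorial, so $\ea(G)=\Ind\ua(G)$ is a
global $\infty$-category. The functor $\ua\to\ua(1)$ is bijective on the
graded endomorphisms of the generator. Hence $\ea(1)\simeq\Mod A$.

\begin{Le}\label{semiadd}
The global $\infty$-category $\ea$ is presentable and equivariantly
semiadditive. For $r:G\to1$ the counit $r_!r^*\to\Id$ is an equivalence.
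\end{Le}

\begin{proof}
Let $\alpha:H\to G$. The functor $\alpha^*$ preserves colimits. For an
$H$-set $T$ the map $T\to G\x_HT$ is an invariant matrix. It induces
$$
\map([G\x_HT],V)\to\map([T],\alpha^*V).
$$
By Lemma \ref{equiv} this is an equivalence for $V=[T']$, and hence for all
$V$. So $\alpha^*$ preserves limits, and its left adjoint satisfies
$\alpha_![T]=[G\x_HT]$. Base change holds for sets. Hence it holds on the
generators, and so everywhere.

For injective $\alpha$ the projection $\alpha^*\alpha_![T]\to[T]$ has the
matrix of the projection $\Z(G\x_HT)\to\Z T$. This is the counit which
identifies induced with coinduced modules. So
$$
\map(V,\alpha_!W)\to\map(\alpha^*V,W)
$$
is an equivalence for generators $V,W$. Passing to colimits, first in $W$
and then in $V$, we get it in general. The last statement holds on the
generator of $\ea(1)$, since a point has one orbit.
\end{proof}

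\subsection{Proof of Theorem \ref{chain}}
Let $B$ be a chain algebra and take the symmetric Toda ring of Example
\ref{dga}. To a complex $X$ assign the differential graded module
$\bigoplus e_iB$ with $\partial e_j=\sum e_iD_{ij}$. This is a functor on
$\ka$, and closed subsets give short exact sequences. It takes $C(x)$ to a
mapping cone of multiplication by $s(x)$. So it is an exact functor to the
derived $\infty$-category of $B$, and $x_*$ is $x$ up to a sign depending
on the degrees. By \eqref{induced} the realization is the ring spectrum of
$B$.

Conversely let $(\La,\kappa)$ be symmetric. By Theorem \ref{cll} and Lemma
\ref{semiadd} we have
$$
\va\simeq\Fun^{\rm L}(\ma,\ma),\qquad\Mod A\simeq\Fun^{\rm L}(\ma,\ea).
$$
Composition makes $\va$ a monoidal $\infty$-category with unit $\one$ which
acts on $\Mod A$. Both products preserve colimits in each variable. The
object $V_G$ acts as $r_!r^*$. So by Lemma \ref{semiadd} the action inverts
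all counits $V_G\to\one$.

Let $\va'$ be the localization of $\va$ at these maps. The objects $V_H$
generate $\va$ under colimits, and base change gives
$V_G\ox V_H\simeq V_{G\x H}$ over $\one$. So the tensor product of
$V_G\to\one$ with $V_H$, on either side, is a local equivalence. Hence the
localization is monoidal, and $\va'$ acts on $\Mod A$. Since $\Mod A$ is
stable, the stabilization of $\va'$ acts as well.

By Theorem \ref{constant} in the Appendix, the unit is a compact generator
of this stabilization, and its graded endomorphism ring is $\Z$. By
\cite[Proposition 7.1.2.6]{HA} the stabilization is therefore the monoidal
$\infty$-category of modules over an $\mathbb E_2$-ring with homotopy $\Z$,
that is, over $H\Z$. It follows that $A=\End(A)$ is the underlying ring
spectrum of an $H\Z$-algebra. Such an algebra comes from a chain algebra by
\cite{shipley}. \qed

\section{Application to Mac Lane cohomology}\label{maclane}

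\subsection{Natural chain maps}
Let $R$ be a ring, $M$ a bimodule and $n\ge3$. A \emph{based complex} is a
precomplex over $R$, placed in degree zero, with $d^2=0$. In other words it
is a finite chain complex of free right $R$-modules with an ordered
homogeneous basis in which $d$ is strictly upper triangular.

An \emph{$n$-cochain} $\phi$ is an operation of degree $-n$ on based
complexes with values in $M$. Thus it gives maps $X\to X\ox_RM$ of degree
$-n$, compatible with based subcomplexes and their quotients. It is a
\emph{cocycle} if $d\phi=\phi d$. It is a \emph{coboundary} if
$\phi=d\psi+\psi d$ for an $(n-1)$-cochain $\psi$. Theorem \ref{hml} says
that $\HML^n(R;M)$ is the group of cocycles modulo coboundaries, and that
the image of $\tau^n$ consists of the classes of symmetric cocycles.

\subsection{Proof of Theorem \ref{hml}}
Let $\La=R\oplus M$, with $M$ in degree $n-2$. Ring spectra with an
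isomorphism $\pi_*A\cong\La$ are classified by the $n$-th topological
Hochschild cohomology of $R$ with coefficients in $M$, naturally in $M$;
see \cite{laza} and \cite[Section 7.4.1]{HA}. This group is $\HML^n(R;M)$
\cite{PW,schwede}. By Theorem \ref{detail} it therefore classifies the Toda
rings $(\La,\kappa)$ up to morphisms with $f_1=\Id$.

Call $|j|-|i|$ the length of the pair $(i,j)$. A matrix over $\La$ is a sum
$d=d'+d''$, where $d'$ has entries in $R$, of length $1$, and $d''$ has
entries in $M$, of length $n-1$. The entries of $\kappa$ have length $2$ or
$n$. We claim that Toda rings correspond to cocycles $\phi$ by the formula
\begin{equation}\label{twostage}
\kappa=d^2+\phi(d')\qquad\text{on defining systems.}
\end{equation}

Let $\kappa$ be given. In length $2$ the formula is \eqref{product}. Hence
based intervals of length $n$ are defining systems, and we let $\phi$ be
the restriction of $\kappa$ to them. Consider any defining system $[i,j]$
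of length $n$. The entries of $d''$ lie in row $i$, at cells of degree
$|j|-1$, or in column $j$, at cells of degree $|i|+1$. Removing them by
(T2) and (T2*) gives \eqref{twostage}. Lemma \ref{juggle}, applied to based
intervals of length $n+1$, gives $d\phi=\phi d$.

Conversely let $\phi$ be a cocycle and define $\kappa$ inductively by
\eqref{twostage}. In (T2) the row $x$ does not affect any path of $d'$ of
length $n$ from $0$ to $j$, because $n\ge3$. So only the term $d^2$
changes, and (T2) holds. In (T1), if $(0,j)$ has length $n+1$, the paths of
$d'$ from $0$ to $j$ span a based complex. Indeed a cell $l$ on such a path
with $(0,l)$ of length $2$ satisfies $l\ll j$. Hence in all cases
$$
(\kappa d)_{0j}=(d^3+\phi d')_{0j}=(d^3+d'\phi)_{0j}=(d\kappa)_{0j}=0.
$$
This proves the claim.

By (M2) a morphism with $f_1=\Id$ has the form $f(X)=d+\psi(d')$ for an
$(n-1)$-cochain $\psi$. If its source and target have the cocycles $\phi$
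and $\phi'$, then \eqref{preserve} gives $\phi=\phi'+d\psi+\psi d$.
Conversely this equation and \eqref{twostage} imply (M1). So we obtain the
required bijection. It is natural in $M$ and both sides preserve products
of bimodules, so it is additive. Finally $\kappa$ is symmetric if and only
if $\phi$ is. The statement on $\tau^n$ thus follows from Theorem
\ref{chain}. \qed

\begin{Exm}
The generator of $\HML^3(\Z;\Z/2\Z)=\Z/2\Z$ is described in \cite{BJP} by
means of the square ring of nilpotent groups of class two. Here is a
cocycle for it.

In a based complex over $\Z$ replace each entry $m$ by $|m|$ numbered
edges, each with the sign of $m$. Two cells at distance two are joined by
equally many positive and negative paths. Match them in lexicographic
order, comparing the middle cells first. On the paths with three edges from
$i$ to $j$ this gives two involutions $\alpha,\beta$ which reverse the
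sign. Let $\epsilon_{ij}\in\Z/2\Z$ be the parity of the permutation
$\alpha\beta$ of the positive paths. Let $d^-$ count the negative edges.
Then $N=d^-d+dd^-$ counts, modulo $2$, the negative paths with two edges.
Put
$$
\phi=\epsilon+d^-N.
$$
On paths with four edges there are three involutions
$\alpha,\beta,\gamma$, and $d\epsilon+\epsilon d$ is the parity of
$\alpha\gamma$ on the positive paths. Since $\alpha$ and $\gamma$ act on
disjoint parts of a path, $\alpha\gamma$ is an involution without fixed
points. Its parity is thus a quarter of the number of all paths, which is
$N^2$. Also $d(d^-N)+(d^-N)d=N^2$. Hence $\phi$ is a cocycle.

Now consider the based complex
$\Z\leftarrow\Z^4\leftarrow\Z^3\leftarrow\Z$ with the matrices
$$
\begin{pmatrix}1&1&-1&-1\end{pmatrix},\qquad
\begin{pmatrix}1&1&0\\1&0&1\\1&1&0\\1&0&1\end{pmatrix},\qquad
\begin{pmatrix}1\\-1\\-1\end{pmatrix}.
$$
Interchange the first two basis vectors of $\Z^4$. Every proper subinterval
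keeps its isomorphism type, so the value of a coboundary does not change.
But $\alpha\beta$ changes by one transposition, so the value of $\phi$
changes. Hence $\phi$ is the generator, and no cocycle in its class is
symmetric.
\end{Exm}

\appendix

\section{Constant global Mackey functors}

\subsection{The localization of the unit}
We keep the notation of \ref{global}. Let $\va'$ be the localization of
$\va$ at the maps $V_G\to\one$. Its objects are those $V$ for which
$V(1)\to V(G)$ is an equivalence for all $G$. The following is a global
form of the Dold--Thom description of $H\Z$ by symmetric products.

\begin{The}\label{constant}
The $\infty$-category $\va'$ is equivalent to that of simplicial
commutative monoids, the localization of $\one$ corresponding to $\N$.
Hence its stabilization is the derived $\infty$-category of $\Z$.
\end{The}

\begin{proof}
Let $U$ be the restriction from $\va$ to global spaces, that is, to product
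preserving presheaves on finite groupoids. It is conservative and preserves
sifted colimits. Let $\PP$ be its left adjoint. Let $q$ be the left adjoint
of the inclusion of spaces as constant global spaces. For a finite groupoid
$\Gamma$ one has $q\Gamma=\pi_0\Gamma$. A global space is a sifted colimit
of finite groupoids.

The object $\PP\Gamma$ is corepresented by $\Gamma$. A span from $\Gamma$
to $G$ with faithful right leg is the same as a finite $G$-set with a
functor from its action groupoid to $\Gamma$. Hence
$$
U\PP\Gamma=\coprod_{k\ge0}\Gamma^k/\!\!/\Sigma_k,\qquad
qU\PP\Gamma=\N[\pi_0\Gamma],
$$
where $\N[-]$ is the free commutative monoid. Extend $\N[-]$ from finite
sets to spaces by sifted colimits. Then $qU\PP\simeq\N[q(-)]$, since both
functors preserve sifted colimits and they agree on finite groupoids. In
particular $U\PP$ preserves $q$-equivalences.

By adjunction $\PP$ takes $q$-equivalences to local equivalences. Every
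$V\in\va$ is the realization of its bar resolution
$(\PP U)^{\bullet+1}V$. Therefore a map in $\va$ is a local equivalence as
soon as $U$ takes it to a $q$-equivalence.

Let $\underline\N\in\va$ send $\Gamma$ to $\N^{\pi_0\Gamma}$, with
transfers given by summation over the fibres. It is local. The map
$\one\to\underline\N$ given by $1\in\N$ sends a finite set to its
cardinality, so $qU$ takes it to the identity of $\N$. Hence
$\underline\N$ is the localization of $\one$.

Local objects are closed under products and sifted colimits, and evaluation
at the trivial group is conservative on them. So $\va'$ is semiadditive and
$\underline\N$ is a compact projective generator, with the discrete
endomorphism semiring $\N$. The first statement now follows from
\cite[5.5.8.22 and 5.5.9.3]{HTT}. The second follows because stabilization
factors through group completion.
\end{proof}

\begin{thebibliography}{99}

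\bibitem{AB} M. Abouzaid and A. J. Blumberg, \emph{Foundation of Floer
homotopy theory I: Flow categories}, arXiv:2404.03193.

\bibitem{BBG} H.-J. Baues, D. Blanc and S. Gondhali, \emph{Higher Toda
brackets and Massey products}, arXiv:1503.02265.

\bibitem{BD} H.-J. Baues and W. Dreckmann, \emph{The cohomology of homotopy
categories and the general linear group}, $K$-Theory 3 (1989), 307--338.

\bibitem{BJP} H.-J. Baues, M. Jibladze and T. Pirashvili, \emph{Third
Mac~Lane cohomology}, Math. Proc. Cambridge Philos. Soc. 144 (2008).

\bibitem{BM} H.-J. Baues and F. Muro, \emph{The algebra of secondary
homotopy operations in ring spectra}, arXiv:math/0610523.

\bibitem{BK} A. I. Bondal and M. M. Kapranov, \emph{Enhanced triangulated
categories}, Mat. Sb. 181 (1990).

\bibitem{CLL1} B. Cnossen, T. Lenz and S. Linskens, \emph{Parametrized
stability and the universal property of global spectra}, arXiv:2301.08240.

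\bibitem{CLL2} B. Cnossen, T. Lenz and S. Linskens, \emph{Parametrized
(higher) semiadditivity and the universality of spans}, arXiv:2403.07676.

\bibitem{DS} D. Dugger and B. Shipley, \emph{Topological equivalences for
differential graded algebras}, Adv. Math. 212 (2007).

\bibitem{kade} T. V. Kadeishvili, \emph{On the homology theory of fibre
spaces}, Russian Math. Surveys 35 (1980).

\bibitem{LM} G. Laures and J. E. McClure, \emph{Multiplicative properties
of Quinn spectra}, Forum Math. 26 (2014).

\bibitem{laza} A. Lazarev, \emph{Homotopy theory of $A_\infty$ ring spectra
and applications to $MU$-modules}, $K$-Theory 24 (2001), 243--281.

\bibitem{HTT} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Studies
170, Princeton, 2009.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem{may} J. P. May, \emph{Matric Massey products}, J. Algebra 12
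(1969).

\bibitem{PW} T. Pirashvili and F. Waldhausen, \emph{Mac~Lane homology and
topological Hochschild homology}, J. Pure Appl. Algebra 82 (1992).

\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{$\Delta$-sets I:
Homotopy theory}, Quart. J. Math. Oxford 22 (1971).

\bibitem{sagave} S. Sagave, \emph{Universal Toda brackets of ring spectra},
Trans. Amer. Math. Soc. 360 (2008), 2767--2808.

\bibitem{sagave2} S. Sagave, \emph{DG-algebras and derived
$A_\infty$-algebras}, J. Reine Angew. Math. 639 (2010).

\bibitem{schwede} S. Schwede, \emph{Stable homotopy of algebraic theories},
Topology 40 (2001).

\bibitem{shipley} B. Shipley, \emph{$H\Z$-algebra spectra are differential
graded algebras}, Amer. J. Math. 129 (2007).

\bibitem{steimle} W. Steimle, \emph{Degeneracies in quasi-categories},
arXiv:1702.08696.

\bibitem{toda} H. Toda, \emph{Composition methods in homotopy groups of
spheres}, Ann. of Math. Studies 49, Princeton, 1962.

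\end{thebibliography}

\end{document}
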